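\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\sym}{\mathfrak{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Rationality for odd orthogonal groups]{Rationality of fields of invariants for odd orthogonal groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14L30, 14E08, 20G05}
\keywords{orthogonal group, rationality problem, quadratic covariant, traceless tensor}

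\begin{abstract}
We prove that, for every sufficiently large odd $n$, all representations of $\SO_n$ have rational fields of invariants. Over all odd $n$ together, at most finitely many irreducible representations can be exceptions.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The purpose of this article is to solve the rationality problem for infinitely many simple groups. For a group $G$, the problem asks whether the field of invariants $\C(V)^G$ is rational for every representation $V$.

Katsylo and Bogomolov \cite{Ka1,Ka2,Ka3,BK} solved it for $\SL_2$, and so for $\SO_3$. In higher rank the known theorems concern particular series of representations, such as ternary forms \cite{SB2,BB} and tuples of matrices \cite{Sa}. For the double cover $\SL_2\times\SL_2$ of $\SO_4$, Ma \cite{Ma}, extending work of Shepherd-Barron \cite{SB1,SB2}, proved rationality for curves of bidegree $(a,b)$ on a quadric surface when $a\ne b$ and $ab$ is even. For generically free representations of $\SO_n$, stable rationality is known, with a number of extra variables linear in $n$ \cite{BBB}. To our knowledge, the problem has not been solved for any simple group of rank greater than one. Our result is as follows.

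\begin{theorem}\label{main}
\begin{enumerate}
\item There is an integer $n_0$ such that $\proj V/\SO_n$ is rational for every odd $n\geq n_0$ and every nonzero representation $V$ of $\SO_n$.
\item The quotient $\proj V/\SO_n$ is rational for all but finitely many pairs $(n,V)$ with $n\geq3$ odd and $V$ irreducible.
\end{enumerate}
\end{theorem}

Since $V/\SO_n$ is birational to $\proj^1\times(\proj V/\SO_n)$, the fields $\C(V)^{\SO_n}$ are rational too. The theorem applies, for example, to alternating forms, to Weyl curvature tensors, and to divisors of any degree on a quadric in $\proj^{n-1}$. The integer $n_0$ is effective but large. We do not compute it, and we do not know whether any exception occurs in (2).

Write $E=\C^n$, and let $[\lambda]$ be the irreducible representation attached to a Young diagram $\lambda$. The main construction starts from two corners of $\lambda$. They give two quadratic covariants $\phi_1,\phi_2\colon[\lambda]\to S^2E$. The commutator $[\phi_1(v),\phi_2(v)]$ is a skew matrix of odd size, and we show that its kernel is generically a line $\C u$. We obtain a map
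\begin{equation}\label{eqn:basic}
[\lambda]\dashrightarrow \mathrm{Gr}(3,E),\qquad v\mapsto\langle u,\ \phi_1(v)u,\ \phi_2(v)u\rangle .
\end{equation}
Its fiber over $E_0$ is cut out by equations which are affine-linear in the part of $v$ supported on $E_0^\perp$. This produces a ruling large enough to turn stable rationality into rationality.

The argument needs a substitute in the following cases:
\begin{itemize}
\item when the first two columns of $\lambda$ are very long, there is no room for $\lambda$ on $E_0^\perp$;
\item when $\lambda$ is a rectangle, it has only one corner;
\item for the rectangles $(1^k)$, $(3)$ and $(4)$, the linear spaces that we use for other rectangles are not available.
\end{itemize}
In the first two cases we fiber the quotient by intersections of quadrics, and find large linear spaces on the generic fiber. For $(1^k)$ and $(3)$ we let the quadratic form on $E$ vary, and for $(4)$ we use an explicit slice. The arguments for $(3)$ and $(4)$ work for all odd $n\geq5$. For $n=5$ and $\lambda=(3)$ they show that the moduli space of K3 surfaces of degree $6$ is rational.

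Several of the tools are borrowed. Taking the kernel of a skew form is the $2$-form trick of Shepherd-Barron, and projecting the fibers of a covariant from a linear space is his method of covariants \cite{SB2}. Varying the quadratic form is an instance of the double fibration of \cite{BK}. Trading the dimension of the fibers against stable rationality of the base is also the scheme of \cite[\S2.1]{Ma}.

We collect general facts in \S\ref{sec:general} and study \eqref{eqn:basic} in \S\ref{sec:commutator}. Intersections of quadrics are the subject of \S\ref{sec:quadrics}. The remaining cases are treated in \S\ref{sec:rest}.

The ground field is $\C$. Quotients are understood birationally, and $\sim$ denotes birational equivalence.

\section{Fibrations and traceless tensors}\label{sec:general}

Let $n=2r+1\geq5$. Let $E$ be the standard quadratic space, with orthonormal basis $e_1,\dots,e_n$. We put $G=\SO(E)$ and let $A\subset G$ be the finite group of diagonal matrices. Elements of $S^2E$ and $\bigwedge^2E$ are viewed as symmetric and skew operators, and $S^2_0E$ is the traceless part of $S^2E$. The letter $\kappa$ denotes positive constants independent of $n$.

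\subsection{A general method}\label{ssec:method}

We use the no-name lemma and the slice method freely (see \cite{CTS}). We also use Miyata's theorem \cite{Mi}: the quotient of a vector space, or of its projectivization, by a group of triangular matrices is rational.

\begin{lemma}\label{small}
Let $F$ be a nondegenerate quadratic space, $D$ a diagonalizable group, and $\Gamma=\OO(F)\times D$ or $\SO(F)\times D$. Let $V$ be a representation of $\Gamma$. Suppose that, up to twisting the summands by characters, either
\begin{enumerate}
\item $V$ is a sum of copies of $F$ and $\C$, or
\item $V$ contains $F\oplus\bigwedge^2F$ or $F\oplus S^2_0F$.
\end{enumerate}
Then $V/\Gamma$ is rational.
\end{lemma}

\begin{proof}
In case (1), apply the Gram--Schmidt process to the given vectors. In case (2), let $(u,\xi)$ be the component in the indicated summand, and apply it to $u,\xi u,\xi^2u,\dots$. We obtain an equivariant map to a homogeneous space of tuples of orthogonal lines. Its fiber is open in a linear subspace of $V$; in case (2) the conditions are that $u$ lies on the first line and $\xi$ is tridiagonal. The stabilizer acts on this subspace diagonalizably, so Miyata's theorem applies.
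\end{proof}

\begin{lemma}\label{fibration}
Let $B$ be a generically free $G$-variety. Suppose that it is obtained from a point, up to equivariant birational equivalence, by a sequence of linearized vector bundles and associated projective or Grassmann bundles. Let $X\dashrightarrow B$ be dominant and equivariant. If the generic fiber of $X/G\dashrightarrow B/G$ is rational over $\C(B)^G$ and has dimension at least $n^2$, then $X/G$ is rational.
\end{lemma}

\begin{proof}
The representation $E^{\oplus n}$ is generically free, with rational quotient by Lemma \ref{small}. The no-name lemma gives
\[
(B/G)\times\C^{n^2}\sim(B\times E^{\oplus n})/G\sim(E^{\oplus n}/G)\times\C^{\dim B}.\qedhere
\]
\end{proof}

Put $K=\C(B)^G$. For a $G$-variety $Z$, we write $Z_K$ for its twist by the generic torsor, that is, the generic fiber of $(B\times Z)/G\dashrightarrow B/G$. The quadratic space $E_K$ has an orthogonal basis, so the torsor reduces to $A$. Hence \emph{an $A$-stable subspace $L$ of a representation $V$ gives a $K$-subspace $L_K\subset V_K$, which over $\overline K$ becomes a $G$-translate of $L$.} Moreover, the group $G_K=\SO(E_K)$ has dense $K$-points.

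\subsection{Traceless tensors}\label{ssec:tensors}

We recall Weyl's construction \cite[Chapter 10]{GW}. Let $\lambda$ be a partition of $d=|\lambda|$, with column lengths $\lambda'_1\geq\lambda'_2\geq\cdots$ and Specht module $S^\lambda$. For a nondegenerate quadratic space $F$, let $T_d(F)\subset F^{\otimes d}$ be the space of traceless tensors, and put
\[
[\lambda]_F=\Hom_{\sym_d}(S^\lambda,T_d(F))\ \subset\ S_\lambda F=\Hom_{\sym_d}(S^\lambda,F^{\otimes d}).
\]
The space $[\lambda]_F$ is nonzero exactly when $\lambda'_1+\lambda'_2\leq\dim F$. It is then irreducible under $\OO(F)$ and carries a nondegenerate symmetric form $(\ ,\ )$. The spaces $[\lambda]=[\lambda]_E$ with $\lambda'_1\leq r$ are the irreducible representations of $G$. From now on we assume $\lambda'_1\leq r$.

Let $\mu$ be obtained from $\lambda$ by removing a corner. Contracting the last factor with $a\in F$ gives a map $\iota^\mu_a\colon[\lambda]_F\to[\mu]_F$. If $F=F_1\perp F_2$, the traceless tensors with exactly one factor in $F_1$ form the $\sym_d$-module induced from $T_{d-1}(F_2)\otimes F_1$. By Frobenius reciprocity we obtain a summand
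\begin{equation}\label{eqn:branch}
\bigoplus_\mu F_1\otimes[\mu]_{F_2}\subset[\lambda]_F,\qquad
\iota_a^{\nu}(y\otimes w)=\delta_{\mu\nu}(a,y)\,w ,
\end{equation}
where $a,y\in F_1$ and $w\in[\mu]_{F_2}$. Note also that $[\lambda]_{F_2}\subset[\lambda]_F$ is killed by every $\iota_a^\mu$ with $a\in F_1$.

\begin{lemma}\label{dimension}
Let $j\in\{2,3\}$ and let $n$ be large. If $|\lambda|\geq j$ and $n-5\leq\dim F\leq n$, every irreducible $\SO(F)$-summand of $[\lambda]_F$ has dimension at least $\kappa n^j$.
\end{lemma}

\begin{proof}
Up to the sign of its last entry, the highest weight is either $\lambda$ or the partition obtained by changing the length of the first column to $\dim F-\lambda'_1\geq r-4$. Its size is at least $j$. So one of $(1^j,0,\dots,0)$ and $(1^{j+1},0,\dots,0)$ is a weight. Now count its conjugates under the Weyl group.
\end{proof}

For $I\subset\{1,\dots,n\}$, let $\chi_I$ be the character of $A$ given by the product of the diagonal entries indexed by $I$.

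\begin{lemma}\label{character}
If $\lambda$ dominates $(2^t,1^e)$, where $2t+e=|\lambda|$, then $\chi_{\{1,\dots,e\}}$ has multiplicity at least $\binom{\lfloor(n-e)/2\rfloor}{t}$ in $[\lambda]$.
\end{lemma}

\begin{proof}
Form $\lfloor(n-e)/2\rfloor$ disjoint pairs $(j,j')$ of indices greater than $e$, and let $\sigma_j$ exchange $e_j$ and $e_{j'}$. Choose $t$ of the pairs. By dominance, $S_\lambda E$ contains a nonzero $\GL(E)$-weight vector $w$ of degree $1$ in each of $e_1,\dots,e_e$ and of degree $2$ in each chosen $e_j$. Any contraction of $w$ is a sum of terms, each fixed by some chosen $\sigma_j$. Hence $\prod_j(1-\sigma_j)w$ is traceless. These tensors are linearly independent, as their weights show.
\end{proof}

Finally, we quote the facts that we need from the classification of generic stabilizers \cite{AVE,Po,GL}.

\begin{theorem}\label{stabilizer}
\begin{enumerate}
\item An irreducible representation of a simple group, of dimension greater than that of the group, has finite generic stabilizer.
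\item The group $G$ acts generically freely on $[2,2]$. For large $n$, it acts generically freely on $\proj[\lambda]$ whenever $|\lambda|\geq3$.
\item The group $\PGL(E)$ acts generically freely on $\proj S^3E$. If $n\geq11$ and $3\leq k\leq r$, it acts generically freely on $\proj\bigwedge^kE$.
\end{enumerate}
\end{theorem}

\section{The commutator of two covariants}\label{sec:commutator}

This section deals with the main case.

\begin{proposition}\label{corners}
For all large $n$, the quotient $\proj[\lambda]/G$ is rational whenever $\lambda$ is not a rectangle and $\lambda'_1+\lambda'_2\leq n-5$.
\end{proposition}

Put $V=[\lambda]$, so that $|\lambda|\geq3$. Let $\mu_1\neq\mu_2$ be obtained by removing a corner, and write $\iota^s=\iota^{\mu_s}$. By Lemma \ref{dimension} we may assume that
\begin{equation}\label{eqn:size}
\dim[\mu_s]_F\geq12n,\qquad \dim[\lambda]_F\geq2n^2
\end{equation}
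for every nondegenerate $F\subset E$ of codimension at most $5$. Define $\phi_s\colon V\to S^2E$ and $\Omega\colon V\to\bigwedge^2E$ by
\[
(\phi_s(v)a,b)=(\iota^s_av,\iota^s_bv),\qquad \Omega=[\phi_1,\phi_2].
\]

\subsection{The incidence variety}

For a subspace $T\subset E$, let $M_T$ be the space of restrictions to $T\times E$ of pairs of symmetric forms on $E$. The covariants $\phi_1,\phi_2$ give a map $\rho_T\colon V\to M_T$.

\begin{lemma}\label{flat}
Let $\dim T\leq3$. The inverse image under $\rho_T$ of a subvariety of codimension $j$ has codimension at least $j$.
\end{lemma}

\begin{proof}
Linear forms on $M_T$ are pairs $\xi=(\xi_1,\xi_2)$ of symmetric operators of rank at most $6$. They pull back to the quadrics $Q_\xi=\tr(\xi_1\phi_1+\xi_2\phi_2)$. We claim that $\rk Q_\xi\geq12n$ if $\xi\neq0$.

The nonzero pairs with $\rk\xi_1,\rk\xi_2\leq6$ form a closed $G$-stable subset of $\proj(S^2E\oplus S^2E)$. By Borel's fixed point theorem, $\rk Q_\xi$ attains its minimum on this set at a highest weight vector. Scalars have rank $n>6$, so this vector is $(c_1x^2,c_2x^2)$ with $x$ isotropic. Say $c_s\neq0$. Let $F_1=\langle x,y\rangle$ be a hyperbolic plane with $(x,y)=1$, and let $F_2=F_1^\perp$. By \eqref{eqn:branch}, $Q_\xi$ is nondegenerate on $y\otimes[\mu_s]_{F_2}$. The claim follows from \eqref{eqn:size}.

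A critical point of $\rho_T$ lies in the radical of some $Q_\xi$ with $\xi\ne0$. As $\dim M_T\leq6n$, the critical locus has codimension at least $6n\geq j$. Elsewhere $\rho_T$ is smooth.
\end{proof}

Consider
\[
Y=\{(v,[u])\in V\times\proj E\ :\ \Omega(v)u=0\}.
\]
Since $n$ is odd, the fibers of $Y\to V$ are nonempty projective spaces. Since $(\Omega u,u)=0$, the set $Y$ is locally defined by $n-1$ equations. So all its components have dimension at least $\dim V$.

For a point of $Y$, put $y_s=\phi_s(v)u$ and $T=\langle u,y_1,y_2\rangle$. When $T$ is nondegenerate, let $\phi_s^0$ be the restriction of $\phi_s$ to $T$ followed by orthogonal projection to $T$, and put $\Omega^0=[\phi_1^0,\phi_2^0]$. Let $Y^\circ\subset Y$ be the open set where $T$ is nondegenerate of dimension $3$ and $\Omega^0\neq0$.

\begin{lemma}\label{dense}
The set $Y^\circ$ is dense in $Y$.
\end{lemma}

\begin{proof}
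We show that $\dim(Y\setminus Y^\circ)<\dim V$. By Lemma \ref{flat}, we may count conditions in $M_T$.

If $\dim T=1$, there are $n-1$ parameters for $[u]$ and $2(n-1)$ conditions.

If $\dim T=2$, the flag $\C u\subset T$ has $2n-3$ parameters. The requirement $\phi_su\in T$ gives $2(n-2)$ conditions. Write $T=\langle u,y\rangle$ and $\phi_su=a_su+b_sy$, with $(b_1,b_2)\neq0$. Then $\Omega u=0$ implies $b_2\phi_1y-b_1\phi_2y\in T$. For fixed $\phi_1u$ and $\phi_2u$, this vector ranges over an affine hyperplane of $E$, so we get at least $n-3$ further conditions. The total $3n-7$ exceeds $2n-3$.

If $\dim T=3$, the triple $(u,y_1,y_2)$ up to a common scalar has $3n-1$ parameters. The equations
\[
\phi_1u=y_1,\qquad\phi_2u=y_2,\qquad\phi_1y_2=\phi_2y_1
\]
define an affine subspace $\Lambda\subset M_T$ of codimension $3n-1$. Indeed, given the first two, $\phi_1y_2$ and $\phi_2y_1$ range independently over the hyperplane $\{z:(z,u)=(y_1,y_2)\}$. We may therefore discard any proper closed set of triples.

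So assume that the Gram matrix of $(u,y_1,y_2)$ is invertible, and that the $(y_1,y_2)$-entry $g$ of its inverse is nonzero. The coordinates $(\phi_1y_1,y_1)$ and $(\phi_2y_2,y_2)$ do not occur in the equations of $\Lambda$. Their product occurs with coefficient $-g$ in
\[
(\Omega^0y_1,y_2)=(\phi^0_2y_1,\phi_1^0y_2)-(\phi_1^0y_1,\phi_2^0y_2).
\]
Thus $\Omega^0=0$ is a nontrivial further condition on $\Lambda$.
\end{proof}

\subsection{A linear slice}

Fix a nondegenerate $3$-space $E_0$. Let $H\subset G$ be its stabilizer, and put
\[
E'=E_0^\perp,\qquad V'=[\lambda]_{E'},\qquad \overline V=V/V'.
\]
Let $\phi_s^0\colon E_0\to E_0$ and $\beta_s\colon E_0\to E'$ be the two blocks of $\phi_s|_{E_0}$. The operators $\phi_s^0(v)$ depend only on the class $\bar v\in\overline V$. For $l\in V'$, $a\in E_0$ and $e\in E'$ we have
\begin{equation}\label{eqn:affine}
(\beta_s(v+l)a,e)=(\beta_s(v)a,e)+(\iota_a^sv,\iota^s_el).
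\end{equation}

Let $S$ be the fiber over $E_0$ of the map $Y^\circ\to\mathrm{Gr}(3,E)$ given by $T$. On $S$, the line $\C u$ is the kernel of the nonzero skew operator $\Omega^0$ on $E_0$. So $S$ is the set of $v\in V$ such that $\Omega^0\neq0$, the vectors $u,\phi_1^0u,\phi_2^0u$ are independent, and
\begin{equation}\label{eqn:slice}
\beta_1u=0,\qquad\beta_2u=0,\qquad\beta_1\phi_2^0u=\beta_2\phi_1^0u .
\end{equation}
The first two requirements are open conditions on $\bar v$. Given $\bar v$, the equations \eqref{eqn:slice} are $3(n-3)$ independent linear conditions on $(\beta_1,\beta_2)$.

\begin{lemma}\label{bundle}
The variety $S$ is irreducible. It is birationally an affine bundle over $\overline V$ of rank $\dim V'-3(n-3)$.
\end{lemma}

\begin{proof}
Consider the affine map $V'\to\Hom(E_0,E')^{\oplus2}$ given by \eqref{eqn:affine}. Let $a$ run over an orthonormal basis of $E_0$. The map fails to be surjective exactly when there are vectors $e_{a,s}\in E'$, not all zero, with
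\[
\sum_{a,s}(\iota_a^sv,\iota^s_{e_{a,s}}l)=0\quad\text{for all } l\in V'.
\]
Suppose $e=e_{a,s}\neq0$. Choose a nondegenerate plane $F_1\subset E'$ containing $e$, and $y\in F_1$ with $(y,e)=1$. Let $F_2$ be the orthogonal complement of $F_1$ in $E'$. By \eqref{eqn:branch}, the sum above pairs $a\otimes[\mu_s]_{F_2}$ and $y\otimes[\mu_s]_{F_2}$ perfectly. So it has rank at least $12n$ as a bilinear form in $(v,l)$.

The vectors $e_{a,s}$ depend on fewer than $6n$ parameters. Hence the locus of non-surjectivity has codimension at least $6n$ in $V$. Every component of $S$ has codimension at most $3(n-3)$, so none lies in this locus. Off the locus, $S$ is an affine bundle over an open subset of $\overline V$.
\end{proof}

By Lemmas \ref{dense} and \ref{bundle}, $Y$ is irreducible of dimension $\dim V$. Its fibers over $V$ are projective spaces, so $Y\to V$ is birational. Thus \eqref{eqn:basic} is well defined, and $\proj V/G\sim\proj S/H$.

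\begin{lemma}\label{free}
The group $H$ acts generically freely on $\proj\overline V$.
\end{lemma}

\begin{proof}
Identify $\overline V$ with $V'^\perp$. Suppose that $(h_0,h')\in\OO(E_0)\times\OO(E')$ lies in $H$ and multiplies a general $\bar v$ by a scalar. Since $(\bar v,\bar v)\neq0$, the scalar is $\pm1$.

On the summand $\bigoplus_sE_0\otimes[\mu_s]_{E'}$, the operator $\phi^0_s$ is the Gram matrix of three arbitrary vectors of $[\mu_s]_{E'}$. So $(\phi_1^0,\phi_2^0)$ is a general pair of symmetric operators, which forces $h_0=\pm1$.

Choose $s$ with $\mu_s\neq(1,1)$. Then $h'$ fixes, up to sign, two general vectors of $[\mu_s]_{E'}$. By Lemma \ref{dimension} and Theorem \ref{stabilizer}(1), the first vector confines $h'$ to a finite group. The second then forces $h'$ to act on $[\mu_s]_{E'}$ as a scalar. Hence $h'=\pm1$. Since $\dim E'$ is even, the determinant condition gives $h_0=1$.

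The element $(1,-1)$ acts with opposite signs on tensors with one and with two factors in $E_0$. The first kind occurs in $\overline V$ by \eqref{eqn:branch}. The second occurs by the same reciprocity argument, because $T_2(E_0)$ contains both irreducible representations of $\sym_2$. Therefore $h'=1$.
\end{proof}

The variety $B=G\times^H\proj\overline V$ is a projective bundle over an open subset of $\mathrm{Gr}(3,E)$. It is generically free by Lemma \ref{free}. By Lemma \ref{bundle} and \eqref{eqn:size}, $\proj V$ is birationally an equivariant affine bundle over $B$ of rank at least $n^2$. Lemma \ref{fibration} now proves Proposition \ref{corners}.

\section{Intersections of quadrics}\label{sec:quadrics}

If $\lambda'_1+\lambda'_2>n-5$, then $\lambda'_2\geq r-3$. So it remains to study diagrams with a long second column, and rectangles. We use the following observation. If a system of quadrics vanishes on a linear space $L$, its members are affine-linear on each coset of $L$.

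\subsection{Large eigenspaces}\label{ssec:large}

Let $\mult(V)$ denote the largest dimension of an eigenspace of $A$ in $V$.

\begin{proposition}\label{large}
Let $n\geq5$ be odd and $V=[\lambda]$. If $\mult(V)\geq n^{17}$, then $\proj V/G$ is rational.
\end{proposition}

\begin{proof}
Let $x_\theta\in\mathfrak{so}(E)$ be a highest root vector. Its square generates a copy of $W=[2,2]$ in the enveloping algebra. It acts on $V$ as a self-adjoint operator, which is nonzero because $\lambda_1+\lambda_2\geq2$. So there is a nonzero quadratic covariant $\Phi\colon V\to W$. Let $Q$ be the space of quadrics spanned by the coordinates of $\Phi$ and by $(v,v)$. It is a $G$-module of dimension $N\leq n^4$.

Any subspace of dimension at least $2N^3(N+1)$ contains a subspace $L_0$ of dimension $2N^3$ on which $Q$ vanishes. Indeed, we can choose a basis of $L_0$ successively, each new vector being subject to $N$ quadratic equations and to $N$ linear equations for each earlier vector. Since $2N^3(N+1)\leq n^{17}$, we can take $L_0$ inside an eigenspace of $A$. It is then $A$-stable.

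Let $k$ be either $\C$, or $K=\C(W)^G$ with all objects twisted as in \S\ref{ssec:method}. We claim that there are a $k$-subspace $L\subset V$ on which $Q$ vanishes and a vector $v\in V$ such that
\begin{equation}\label{eqn:perfect}
Q\to L^\vee,\qquad q\mapsto q(v,\cdot)
\end{equation}
is bijective. Suppose inductively that $\dim L=j<N$ and that \eqref{eqn:perfect} has rank $j$. Take $q\neq0$ in its kernel.

The translates of $q$ span a module of dimension at most $N$. Their common radical is zero because $V$ is irreducible. Hence some translate has rank at least $2N^2$ on $V\times L_0$. By density of $k$-points in the group, $q$ has rank at least $2N^2$ on $V\times gL_0$ for some $k$-point $g$.

Let $M$ be the space of vectors orthogonal to $L$ for all members of $Q$. Its codimension is less than $N^2$. So there are $v'\in M$ and $l\in M\cap gL_0$ with $q(v',l)\neq0$. Replace $L$ by $L+kl$, and $v$ by $v+tv'$ for general $t$. The system $Q$ still vanishes on $L$, and the rank of \eqref{eqn:perfect} increases by one. This proves the claim.

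Now consider the map $\proj V\dashrightarrow W$ sending $[v]$ to $\Phi(v)/(v,v)$. For $k=\C$, the claim shows that $V\to(V/L)\times Q^\vee$ is birational. So our map is dominant, and its generic fiber is geometrically irreducible of dimension $\dim V-N$.

The generic fiber of $\proj V/G\dashrightarrow W/G$ is defined in $\proj V_K$ by $\Phi(v)=(v,v)w$ and $(v,v)\ne0$, for the tautological point $w\in W_K$. For $k=K$, the claim shows that projection from $L$ makes it birationally an affine line bundle over $\proj(V_K/L)$. Hence it is rational over $K$. We conclude by Theorem \ref{stabilizer}(2) and Lemma \ref{fibration}.
\end{proof}

\begin{lemma}\label{multiplicity}
For all large $n$, we have $\mult([\lambda])\geq n^{17}$ if $\lambda'_2\geq19$, or if $\lambda=(m^k)$ with $m\geq36$.
\end{lemma}

\begin{proof}
The Cartan product $[\mu]\times[\nu]\to[\mu+\nu]$ has no zero divisors. Multiplying by an eigenvector of $A$, we get $\mult([\mu+\nu])\geq\mult([\mu])$. So we may delete columns of $\lambda$.

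In the first case we may assume $\lambda=(2^k,1^j)$ with $k\geq19$ and $k+j\leq r$. By Pieri's rule, $[\lambda]$ is the kernel of the contraction $S_\lambda E\to S_{\lambda^-}E$, where $\lambda^-=(2^{k-1},1^j)$. Fix a set $J$ of $j$ indices. In $S_\lambda E$, consider the weight spaces of degree $1$ at the indices of $J$ and of degree $2$ at $k$ other indices. They are one-dimensional, and $A$ acts on them by $\chi_J$. The contraction maps their sum to the analogous sum for $\lambda^-$. Since $n-j\geq r+1+k$, we obtain
\[
\mult([\lambda])\geq\binom{n-j}{k}-\binom{n-j}{k-1}\geq\frac1n\binom{n-j}{k}\geq\frac1n\binom{r+20}{19}\geq\kappa n^{18}.
\]

In the second case we may assume $k\leq18$ and $m=36$. Then Lemma \ref{character} gives $\mult([\lambda])\geq\binom r{18k}\geq\kappa n^{18}$.
\end{proof}

Apart from the columns $(1^k)$, only the finitely many rectangles $(m^k)$ with $2\leq m\leq35$ and $k\leq18$ are left. In the rest of this section we fix one of them, with $d=mk\geq4$. We put $V=[m^k]$, and allow $\kappa$ and the meaning of ``large'' to depend on $d$.

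\subsection{A criterion for rectangles}

An operator $\eta\in S^2E$ acts on $S_\lambda E$ as an element of $\mathfrak{gl}(E)$. Put $\phi_\eta(v,v')=(v,\eta\cdot v')$ for $v,v'\in V$. These symmetric forms are the coordinates of a quadratic covariant $\phi\colon V\to S^2E$.

\begin{lemma}\label{criterion}
Let $n$ be large. Let $L\subset V$ be an $A$-stable subspace on which all the forms $\phi_\eta$ vanish. Suppose that $S^2E\setminus0$ is a finite union of locally closed sets $\Sigma$ such that
\begin{equation}\label{eqn:rank}
\rk(\phi_\eta|_{V\times L})\geq\dim\Sigma+2n\qquad(\eta\in\Sigma).
\end{equation}
Then $\proj V/G$ is rational.
\end{lemma}

\begin{proof}
We first construct an auxiliary covariant. Let $U=E$ if $d$ is odd, and $U=\bigwedge^2E$ if $d$ is even. By Lemma \ref{character} with $e=1$ or $2$, we have $\Hom_A(V,U)\neq0$. A general orbit in $S^2E$ is closed, with stabilizer conjugate to $A$. Hence there is a nonzero homogeneous covariant $\xi\mapsto\psi_\xi$ from $S^2E$ to $\Hom(V,U)$.

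For general diagonal $\xi$, the image of $\psi_\xi$ is a sum of coordinate lines of $U$. The set of these lines is nonempty and is stable under permutations of the coordinates. So $\psi_\xi$ is surjective for $\xi$ in a dense invariant open cone $\mathcal U\subset S^2E$. For $\xi\in\mathcal U$ and $[u]\in\proj E$, put
\[
V_{\xi,u}=\begin{cases}\{v:\psi_\xi(v)\in\C u\}& (d\text{ odd}),\\ \{v:\psi_\xi(v)u=0\}&(d\text{ even}).\end{cases}
\]
This subspace has codimension $n-1$ in $V$.

Next let $V_1\subset V$ be any subspace of codimension $n-1$. Put $L_1=L\cap V_1$ and $N=\dim S^2E$. By \eqref{eqn:rank}, the pairs $(v,\eta)$ with $v\in V_1$, $\eta\neq0$ and $\phi_\eta(v,L_1)=0$ form a set of dimension at most $\dim V_1-2$. So the locus in $V_1$ where the linear map $\phi(v,\cdot)\colon L_1\to S^2E$ has corank $j\geq1$ has codimension at least $j+2$.

This locus is a union of cosets of $L_1$, on each of which $\phi$ is affine of rank $N-j$. It therefore meets any fiber of $\phi|_{V_1}$ in dimension less than $\dim V_1-N$. It follows that every fiber of $\phi|_{V_1}$ is irreducible of dimension $\dim V_1-N$, and is birationally an affine bundle over $V_1/L_1$.

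Now let
\[
Y=\{(v,[u])\ :\ \phi(v)\in\mathcal U,\ v\in V_{\phi(v),u}\}.
\]
It is cut out by $N$ equations in the vector bundle over $\mathcal U\times\proj E$ with fibers $V_{\xi,u}$. By the last paragraph, its fibers over $\mathcal U\times\proj E$ are all irreducible of the expected dimension. So $Y$ is irreducible of dimension $\dim V$. The fibers of $Y\to\phi^{-1}(\mathcal U)$ are nonempty projective spaces, so $Y\to V$ is birational.

We have obtained a dominant map $\proj V\dashrightarrow B=\proj S^2E\times\proj E$, and $G$ acts generically freely on $B$. Let $K=\C(B)^G$, and let $([\xi],[u])$ be the tautological point of $B_K$. The generic fiber of $\proj V/G\dashrightarrow B/G$ consists of the points $[v]\in\proj(V_K)_{\xi,u}$ for which $\phi(v)$ is a nonzero multiple of $\xi$.

Over $\overline K$, the subspace $L_K$ is a translate of $L$, so the analysis above applies to it. Projection from $L_K\cap(V_K)_{\xi,u}$ makes the generic fiber birationally an affine bundle over a projective space, all defined over $K$. Its dimension is at least $n^2$ by Lemma \ref{dimension}, so Lemma \ref{fibration} applies.
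\end{proof}

\subsection{The case $\lambda=(m^k)$ with $m,k\geq2$}\label{ssec:code}

For a set $I$ of $d$ indices, let $V_I\subset S_\lambda E$ be the weight space of degree $1$ at each index of $I$. It consists of traceless tensors, and its dimension is $\dim S^\lambda\geq2$. Choose a nonzero isotropic vector $l_I\in V_I$.

Identify the indices with $\Z/n$. Following Graham and Sloane \cite{GS}, let $\mathcal C$ be the family of $d$-subsets with sum zero. Every $(d-1)$-subset lies in at most one member of $\mathcal C$. Put
\[
L=\bigoplus_{I\in\mathcal C}\C l_I .
\]
Distinct members of $\mathcal C$ differ in at least two elements, and $\phi_\eta(l_I,l_I)=\bigl(\sum_{i\in I}\eta_{ii}\bigr)(l_I,l_I)=0$. So all the forms $\phi_\eta$ vanish on $L$.

To check \eqref{eqn:rank}, consider the components of $\eta\cdot l_I$ in the spaces $V_J$. The $J$-component is nonzero exactly in two cases:
\begin{itemize}
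\item $J=I$ and $\sum_{i\in I}\eta_{ii}\neq0$;
\item $J$ is obtained from $I$ by replacing $i$ with some $j\notin I$, and $\eta_{ij}\neq0$.
\end{itemize}
Let $\nu$ be the number of $I\in\mathcal C$ having some nonzero component. Each $J$ receives components from at most $d$ members of $\mathcal C$. Choose such an $I$ and a corresponding $J$, discard all members that contribute to $J$, and repeat. This gives a triangular system, so $\rk(\phi_\eta|_{V\times L})\geq\nu/d$.

Stratify $S^2E\setminus0$ by the set of rows containing a nonzero off-diagonal entry. If there are $s$ such rows, the stratum has dimension at most $(s+1)n$. As $d\geq4$, it suffices to prove that $\nu\geq\kappa(s+1)n^{d-2}$.

Given $i\neq j$, at least $\kappa n^{d-2}$ members of $\mathcal C$ contain $i$ but not $j$. Indeed, choose $d-2$ further elements freely and solve for the last one; only $O(n^{d-3})$ choices produce a coincidence. Each member contains $d$ indices, so the bound follows when $s\geq1$.

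Let $s=0$, and put $f(i)=\eta_{ii}$. If $f$ is constant, then $\nu=|\mathcal C|$. Otherwise $g(a)=f(a+1)-f(a)$ is not constant, since its values sum to zero. Choose $a$ such that the value $g(a)$ is taken at most $n/2$ times. There are at least $n/2-2$ elements $b\neq a\pm1$ with $g(b)\neq g(a)$.

For each such $b$, the pairs $\{a+1,b\}$ and $\{a,b+1\}$ have the same sum in $\Z/n$ but different sums of $f$. At least $\kappa n^{d-3}$ sets of size $d-2$ complete both pairs to members of $\mathcal C$. In each case the sum of $f$ is nonzero on one of the two members. A given member arises at most $2d$ times, so $\nu\geq\kappa n^{d-2}$.

Lemma \ref{criterion} shows that $\proj V/G$ is rational for large $n$.

\subsection{The case $\lambda=(d)$ with $d\geq5$}\label{ssec:row}

Here $V$ is the space of harmonic polynomials of degree $d$ in $x_1,\dots,x_n$. Up to a constant, the monomials are orthogonal with $(x^\alpha,x^\alpha)=\alpha!$, and $\eta$ acts as $\sum\eta_{ij}x_i\partial_j$.

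Form $\lfloor n/3\rfloor$ disjoint blocks of three variables. For a block $b=\{x,y,z\}$ put $h_b=x^2+\zeta y^2+\zeta^2z^2$, where $\zeta=e^{2\pi i/3}$. This polynomial is harmonic, $(h_b,h_b)=0$, and its complex conjugate satisfies $(\bar h_b,h_b)\neq0$. Let $L$ be spanned by the products
\[
h_bh_cx_I,
\]
where $b\neq c$, and $x_I$ is a squarefree monomial of degree $d-4$ in variables outside $b$ and $c$. These products are harmonic, and they are eigenvectors of $A$.

Let $l=h_bh_cx_I$ and $l'$ be two of them. One of the blocks of $l$, say $b$, does not contain $x_i$. Then $\partial_il$ is $h_b$ times a polynomial in the other variables. The factor of $\partial_jl'$ in the variables of $b$ is either $h_b$ or a multiple of a squarefree monomial. In both cases $(\partial_il,\partial_jl')=0$. So all the forms $\phi_\eta$ vanish on $L$.

Stratify $S^2E\setminus0$ by $\rho=\min_{\tau\in\C}\rk(\eta-\tau)$. The corresponding set has dimension at most $\rho n+1$. If $\rho=0$, the rank in \eqref{eqn:rank} is $\dim L\geq\kappa n^3$.

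Let $\rho\geq1$, and put $\rho'=\min(\rho,\lfloor n/24\rfloor)$. There is a set $J$ of at most $4\rho'$ indices such that the principal submatrix $\eta_J$ satisfies $\rk(\eta_J-\tau)\geq\rho'$ for all $\tau$. To see this, start with any $2\rho'$ indices. At most one value of $\tau$ violates the inequality. If one does, add the rows and columns of a nonzero minor of $\eta-\tau$ of size $\rho'$.

Fix a set $I_0$ of $d-5$ indices outside $J$. At least $n/7$ blocks avoid $J\cup I_0$. For such blocks and for $i,j\in J$, consider
\[
\phi_\eta(\bar h_{b'}\bar h_{c'}x_{I_0}x_j,\ h_bh_cx_{I_0}x_i).
\]
This vanishes unless $\{b,c\}=\{b',c'\}$. In that case it is a nonzero constant times $\eta_{ij}+\tau_{bc}\delta_{ij}$, where $\tau_{bc}$ does not depend on $i,j$. Hence the rank in \eqref{eqn:rank} is at least $\kappa n^2\rho'\geq\kappa n^2\rho/25$.

Again Lemma \ref{criterion} shows that $\proj V/G$ is rational for large $n$.

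\section{The remaining cases}\label{sec:rest}

For large $n$, the irreducible representations with $|\lambda|\geq3$ not yet treated are
\[
\lambda=(1^k)\ \ (3\leq k\leq r),\qquad\lambda=(3),\qquad\lambda=(4).
\]
We handle the first two by one method, and the third separately. The proof of Theorem \ref{main} is completed in \S\ref{ssec:end}.

\subsection{Varying the quadratic form}

Since $n$ is odd, $G$ is the stabilizer in $\PGL(E)$ of a point in the open orbit of $\proj S^2E^\vee$. We use this to pass from $G$ to $\PGL(E)$.

Let $U$ be a representation of $\GL(E)$ such that $\PGL(E)$ acts generically freely on $\proj U$. Put $K=\C(\proj U)^{\PGL(E)}$, and let $\alpha$ be the Brauer class of the twist $(\proj E)_K$. Twisted linear subspaces of $(\proj S^2E^\vee)_K$ have class $-2\alpha$.

\begin{lemma}\label{severi}
Let $P$ be a Severi--Brauer variety over $K$ of class $-2\alpha$. Let $\mathcal F$ be $\proj E^\vee$ or the variety of complete flags in $E$. If $\dim P\geq\dim\mathcal F+n-1$, then $P\sim\mathcal F_K\times\proj^j$ over $K$ for some $j$.
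\end{lemma}

\begin{proof}
Let $P_0\subset P$ be a minimal twisted linear subspace. Then $\dim P_0\leq n-1$, and projection from a complementary twisted subspace makes $P$ birationally a vector bundle over $P_0$. The order of $\alpha$ divides $n$, so it is odd. Therefore $\alpha$ splits over both $K(P_0)$ and $K(\mathcal F_K)$, and
\[
P_0\times\proj^{\dim\mathcal F}\sim P_0\times\mathcal F_K\sim\mathcal F_K\times\proj^{\dim P_0}.\qedhere
\]
\end{proof}

\subsection{The case $\lambda=(1^k)$}

Let $n\geq11$. The space $V=\bigwedge^kE$ is a representation of $\GL(E)$, so
\[
\proj V/G\sim(\proj V\times\proj S^2E^\vee)/\PGL(E).
\]
By Theorem \ref{stabilizer}(3) we may take $U=V$. The right-hand side has generic fiber $P=(\proj S^2E^\vee)_K$ over $\proj V/\PGL(E)$, and $\dim P=\binom n2+n-1$. So Lemma \ref{severi} applies with $\mathcal F$ the flag variety. Up to a factor $\proj^j$, the quotient $\proj V/G$ is then birational to the quotient of $\proj V$ by a Borel subgroup of $\GL(E)$. This is rational by Miyata's theorem.

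\subsection{The case $\lambda=(3)$}

Let $n\geq5$ and $V=[3]$. Then $\proj V/G$ is birational to the quotient by $\PGL(E)$ of the irreducible variety
\[
\{([f],[q])\in\proj S^3E\times\proj S^2E^\vee\ :\ q\text{ is nondegenerate},\ q\cdot f=0\},
\]
where $q\cdot f\in E$ is the contraction.

For $f=\sum e_i^3$, the map $q\mapsto q\cdot f$ is surjective and its kernel contains nondegenerate forms. So our variety is birationally a projective bundle over $\proj S^3E$, with fibers of dimension $\binom n2-1\geq2(n-1)$. By Theorem \ref{stabilizer}(3) and Lemma \ref{severi}, it suffices to show that
\[
X=(\proj S^3E\times\proj E^\vee)/\PGL(E)
\]
is rational.

A general cubic and a point of $\proj E^\vee$ determine a polar hyperplane. This brings the cubic to the form $x^3+xg_2+g_3$, with $g_i\in S^iF$ and $\dim F=n-1$. Hence
\[
X\sim(S^2F\oplus S^3F)/\GL(F)\sim(F\oplus[3]_F)/\OO(F).
\]
Apply the slice method to the line spanned by the component in $F$. We get a representation of $\OO(F')\times\OO_1$, where $\dim F'=n-2$. Up to twists by characters it contains $F'\oplus S^2_0F'$, coming from $[3]_F$. So $X$ is rational by Lemma \ref{small}.

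\subsection{The case $\lambda=(4)$}

Let $n\geq5$ and $V=[4]$, with the conventions of \S\ref{ssec:row}. Put $\phi_{ij}(v)=(\partial_iv,\partial_jv)$ and
\[
Z=\{v\in V:\phi_{ij}(v)=0\text{ for }i\neq j\}.
\]
By Borel's theorem, the least rank of $\phi_\eta$ for $0\neq\eta\in S^2_0E$ is attained at $\eta=x^2$ with $x$ isotropic. There it equals $\dim[3]$, because $\partial_x\colon[4]\to[3]$ is surjective. As $\dim[3]>n^2$, the critical locus of the traceless part $V\to S^2_0E$ of $\phi$ has codimension at least $\binom n2+2$.

So this map is dominant, and the cone $Z$ is a normal complete intersection, hence irreducible. Diagonalizing $\phi(v)$, we obtain
\[
\proj V/G\sim\proj Z/\Gamma,
\]
where $\Gamma\subset G$ is the group of signed permutation matrices of determinant one. Since $n$ is odd, $\Gamma$ is isomorphic to the Weyl group of type $D_n$.

Decompose $V=L\oplus V_2\oplus V_4$ according to the number of variables occurring to an odd power. The quadrics $\phi_{ij}$ with $i\neq j$ vanish on $L=V^A$. An element of $L$ can be written uniquely as
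\[
l=\sum_{i<j}w_{ij}(x_i^4-6x_i^2x_j^2+x_j^4).
\]
Put $w_{ji}=w_{ij}$ and $R_i=\sum_{j\neq i}w_{ij}$. Consider the harmonic quartic
\[
v=\sum_{i<j}x_ix_j\Bigl((n-2)(x_i^2+x_j^2)-6\sum_{k\neq i,j}x_k^2\Bigr).
\]
We have
\[
x_j\partial_il=4R_ix_i^3x_j-12w_{ij}x_ix_j^3-12\sum_{k\neq i,j}w_{ik}x_ix_jx_k^2,
\]
and therefore
\[
(v,\,x_j\partial_il+x_i\partial_jl)=24\bigl((n+4)(R_i+R_j)-6nw_{ij}\bigr).
\]
The operator $(w_{ij})\mapsto(R_i+R_j)$ has eigenvalues $2(n-1)$, $n-2$ and $0$. So the operator in the last bracket has eigenvalues $2(n^2-4)$, $n^2-4n-8$ and $-6n$, none of which is zero. Thus a general coset of $L$ meets $Z$ in exactly one point, and $\proj Z/\Gamma\sim\proj(V_2\oplus V_4)/\Gamma$.

The group $\Gamma$ acts faithfully on $\proj V_2$, and $\dim V_4=\binom n4\geq n$. By the no-name lemma, the last quotient is birational to the product of an affine space and the quotient of the reflection representation of $\Gamma$. Hence it is rational.

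\subsection{Small and reducible representations}\label{ssec:end}

Let $n$ be large, and let $V$ be any nonzero representation. Suppose that it contains some $[\lambda]$ with $|\lambda|\geq3$. The projection $\proj V\dashrightarrow\proj[\lambda]$ is a linearized vector bundle. By Theorem \ref{stabilizer}(2), the no-name lemma and the cases already treated, $\proj V/G$ is rational.

Otherwise $V$ is a sum of copies of $\C$, $E$, $\bigwedge^2E$ and $S^2_0E$. If $E$ occurs, or if $V$ is trivial, Lemma \ref{small} applies with $D=\C^\times$. So assume that $E$ does not occur. There are three possibilities.

If $V$ has exactly one nontrivial summand, then $V/G$ is birational to an affine space with homogeneous coordinates, given by the characteristic polynomial and the trivial summands. So $\proj V/G$ is birational to a weighted projective space.

If $V=\bigwedge^2E\oplus V_1$ with $V_1$ nontrivial, apply the slice method to the kernel of the first component. The slice is the representation $\bigwedge^2F\oplus V_1$ of $\OO(F)$, with $\dim F=n-1$. The summand $V_1$ contains a twist of $F$, so Lemma \ref{small} applies again.

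In the last case $V$ contains two copies of $S^2_0E$, with components $\xi_1,\xi_2$. For regular $\xi_1$, the map $[\xi_1,\cdot]\colon S_0^2E\to\bigwedge^2E$ is surjective. Hence the kernel of $[\xi_1,\xi_2]$ is generically a line $\C u$, and the pair $(\xi_1,\C u)$ is general. The Gram--Schmidt process for $u,\xi_1u,\xi_1^2u,\dots$ reduces the group to $A$. The slice is defined by requiring $\xi_1$ to be tridiagonal and $[\xi_1,\xi_2]e_1=0$. Its projectivization is birationally a linearized vector bundle over the projective space of tridiagonal $\xi_1$, on which $A$ acts faithfully. The no-name lemma and Miyata's theorem give rationality.

This proves Theorem \ref{main}(1). For part (2), only finitely many $n$ remain. The case $n=3$ is known \cite{Ka1,Ka2,BK}. For fixed odd $n\geq5$, all but finitely many irreducible representations have dimension at least $2^{n-1}n^{17}$. Since $|A|=2^{n-1}$, these satisfy $\mult(V)\geq n^{17}$, and Proposition \ref{large} applies to them. The proof of Theorem \ref{main} is complete.

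\end{document}
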